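\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bem}[1]{\textbf{#1}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\minus}{\smallsetminus}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\mm}{\mathfrak m}

\begin{document}

\title{Polytopality of subword complexes in Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Knutson and Miller proved that subword complexes are balls or spheres, and
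asked whether the spheres are boundaries of convex polytopes.  The answer is
shown here to be no.  More precisely, the spherical subword complexes of an
arbitrary Coxeter system are all polytopal if and only if the system has no
standard parabolic subgroup of type $A_3$, $B_3$, or~$H_3$.  It follows that
for all large~$k$, the complex of $k$-triangulations of a convex $n$-gon is
polytopal only when $n \leq 2k+3$.  This disproves the polytopality
conjecture for multi-associahedra.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A word $Q$ in the simple reflections of a Coxeter group~$\Pi$ and an element
$\pi \in \Pi$ determine a subword complex $\Delta(Q,\pi)$, whose facets are
the complements of the reduced expressions for~$\pi$ in~$Q$.  Knutson and
Miller proved that this complex is a sphere when $\pi$ is the Demazure product
of~$Q$, and otherwise a ball \cite[Theorem~3.7 and Corollary~3.8]{KM}.  Can the
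topological conclusion be strengthened to a convex one?  That is, is every
spherical subword complex the boundary of a simplicial polytope
\cite[Question~6.4]{KM}?

Our main result, Theorem~\ref{thm:main}, determines the Coxeter systems, finite
or infinite, for which it can.  They are exactly those in which no three simple
reflections generate a group of type $A_3$, $B_3$, or~$H_3$.  The general
answer is therefore no, and it is no already in the symmetric group~$S_4$: for
large~$p$, the sphere $\Delta((s_1s_2s_3)^p,w_0)$ is not polytopal.

The best known special case concerns the complex $\Delta_{n,k}$ of
$k$-triangulations of a convex $n$-gon, which is a subword complex by work of
Pilaud and Pocchiola \cite{PP} and Stump \cite{Stu}.  The conjecture that
$\Delta_{n,k}$ is always polytopal goes back to Jonsson \cite{Jon}.  It holds
when $k=1$ or $n \leq 2k+3$; see \cite{CLS}.  Corollary~\ref{cor:multi} says
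that once $k$ is large, it fails for every $n \geq 2k+4$.  The proof uses
compactness and does not say how large $k$ must be.

Earlier work produced either realizations or obstructions to particular
constructions.  Ceballos, Labb\'e, and Stump \cite{CLS} realized the spheres of
rank~$2$ using cyclic polytopes, and Pilaud and Stump \cite{PS} realized the
root independent ones in finite type using brick polytopes.  Bossinger, Gorsky,
and Simental \cite{BGS} recently treated the larger class of double root free
words in finite Weyl groups, and Li \cite{Li} extended this to all Coxeter
groups.  Crespo Ruiz and Santos \cite{CS} realized $\Delta_{9,2}$,
$\Delta_{10,2}$, and $\Delta_{10,3}$ using rigidity matrices, and showed that
their method fails for larger parameters; see also \cite{Cre}.  Closest to our
setting is the work of Bergeron, Ceballos, and Labb\'e \cite{BCL}, continued in
\cite{Lab}, which approaches the question through Gale duality and realizes all
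spherical subword complexes of type~$A_3$ as complete fans.  Thus our
counterexamples in~$S_4$ are fans, although they are not polytopes.

We also work with Gale diagrams.  If arbitrarily long words were polytopal,
Ramsey's theorem would give a Gale diagram, over a nonarchimedean field, that
looks the same at all positions of an infinite word.  We show that such a
diagram must degenerate when one half of the word is viewed at the scale of the
other half, and that the reduced words in rank~$3$ allow no such degeneration.
Homogeneous sequences of this kind are the indiscernibles of Ehrenfeucht and
Mostowski \cite{EM}; their use to separate scales in real geometry is in the
spirit of Bukh and Matou\v sek \cite{BM}.  The positive half of the theorem
builds Gale diagrams one dihedral block at a time.  This extends the moves of
Gorsky \cite{Gor}, which act on subword complexes by edge subdivisions.

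Section~\ref{sec:gale} states the main theorem and translates it into linear
algebra.  Section~\ref{sec:circuits} rules out degenerations, and
Section~\ref{sec:non} deduces the negative half of the theorem.  The positive
half is proved in Section~\ref{sec:poly}, which is independent of the two
sections before it.  Multi-associahedra are treated in
Section~\ref{sec:multi}, and Section~\ref{sec:open} lists what remains open.

\section{Gale diagrams}\label{sec:gale}

Let $(\Pi,\Sigma)$ be a Coxeter system; see \cite{BB,Hum} for background.
Write $m_{st}$ for the order of~$st$, and call $s,t \in \Sigma$ \bem{adjacent}
if $m_{st} \geq 3$.  For $J \subseteq \Sigma$, let $\Pi_J$ be the subgroup
generated by~$J$, and let $w_J$ be its longest element if it is finite.  A
\bem{$J$-word} is a word with all letters in~$J$.  Descents are right descents
unless otherwise stated.

A subword of~$Q$ \bem{represents}~$\pi$ if it is a reduced expression
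for~$\pi$.  The \bem{Demazure product} $\delta(Q)$ is the identity for the
empty word, and $\delta(Qs)$ is the longer of $\delta(Q)$ and $\delta(Q)s$.
Some subword of~$Q$ represents~$\pi$ if and only if $\delta(Q) \geq \pi$ in
Bruhat order \cite[Lemma~3.4]{KM}.  The spherical subword complexes are the
complexes $\Delta(Q) = \Delta(Q,\delta(Q))$.  We call $\Delta(Q)$, and also the
word~$Q$, \bem{polytopal} if $\Delta(Q)$ is isomorphic to the boundary complex
of a simplicial convex polytope.  The complex $\{\varnothing\}$ counts as the
boundary of a point.

\begin{thm}\label{thm:main}
Every spherical subword complex of $(\Pi,\Sigma)$ is polytopal if and only if
no three elements of\/ $\Sigma$ generate a group of type $A_3$, $B_3$,
or~$H_3$.
\end{thm}

The complex of a $J$-word is the same in~$\Pi$ as in~$\Pi_J$, so the two
directions are Theorems~\ref{thm:non} and~\ref{thm:poly}.  Both rest on a
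standard form of Gale duality (compare \cite{BCL}), which we prove for
completeness.

\begin{defn}
A \bem{circuit} is a minimal linearly dependent list of vectors over an ordered
field.  It is \bem{positive} if it has a dependence with all coefficients
positive.  If $\length(\delta(Q)) = N \geq 1$, a \bem{Gale diagram} for~$Q$
assigns a vector $f_j \in \RR^{N-1}$ to each position~$j$ of~$Q$ so that every
subword representing $\delta(Q)$ is a positive circuit.
\end{defn}

For $N$ vectors in $\RR^{N-1}$, being a positive circuit is an open condition.
It means that the vectors span and have a dependence with positive
coefficients.

\begin{lemma}\label{lemma:gale}
A nonempty word is polytopal if and only if it has a Gale diagram.  In
particular, a subword of a polytopal word with the same Demazure product is
polytopal.
\end{lemma}
\begin{proof}
Let $Q$ have size~$M$.  Suppose $\Delta(Q)$ is the boundary of a polytope,
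necessarily of dimension $M-N$.  Send each position of~$Q$ to its vertex, or to
an interior point if it is not a vertex.  The values of affine functions at
these points form a subspace $A \subseteq \RR^M$ of dimension $M-N+1$.  Let
$f_j$ be the image of the $j$th unit vector in $\RR^M/A$.  If $P$ represents
$\delta(Q)$, then the dependences supported on~$P$ are the affine functions
vanishing on the facet $Q \minus P$.  They are the multiples of one function,
which is positive on~$P$.

Conversely, a Gale diagram defines a polytope
\[
  \Big\{\lambda \in \RR_{\geq 0}^M \;\Big|\; \sum \lambda_j f_j = 0
  \text{ and } \sum \lambda_j = 1\Big\}
\]
of dimension $M-N$.  Each $P$ representing $\delta(Q)$ is the support of a
simple vertex.  The edges at this vertex are supported on the sets $P \cup j$
for $j \notin P$.  As $\Delta(Q)$ is a sphere, $P \cup j$ contains a second
subword representing $\delta(Q)$, which supports the other end of the edge.
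The graph of a polytope is connected, so all vertices arise in this way.  Hence
the polytope is simple, and its polar has boundary complex~$\Delta(Q)$.
\end{proof}

We use the geometric representation of~$\Pi$, with simple roots~$\alpha_s$ and
invariant form $(\alpha_s,\alpha_t) = -\kappa_{st}$, where $\kappa_{st} =
\cos(180^\circ/m_{st})$.  Recall that $s$ is a descent of~$x$ exactly when
$x\alpha_s$ is negative.

\begin{lemma}\label{lemma:root}
Let $C \subseteq \Sigma$, let $v \in \Pi_C$, and let $s \in \Sigma \minus C$.
Then $v\alpha_s = \alpha_s + \eta$, where $\eta$ is a nonnegative combination
of the roots $\alpha_c$ with $c \in C$.  If a reduced word for~$v$ uses a
letter adjacent to~$s$, then for some $c \in C$ adjacent to~$s$, the
coefficient of $\alpha_c$ in~$\eta$ is at least $2\kappa_{cs}$.
\end{lemma}
\begin{proof}
Apply the letters of a reduced word one at a time.  If $cv' > v'$ in~$\Pi_C$,
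then $c$ adds $-2(\alpha_s, v'^{-1}\alpha_c)\,\alpha_c$ to $v'\alpha_s$.  This
is a nonnegative multiple of~$\alpha_c$, because $v'^{-1}\alpha_c$ is a
positive root of~$\Pi_C$.  The first letter~$c$ adjacent to~$s$ adds exactly
$2\kappa_{cs}\alpha_c$.
\end{proof}

\section{Circuits and reduced words}\label{sec:circuits}

In this section and the next, $\Pi$ has type $A_3$, $B_3$, or~$H_3$, and
$\Sigma = \{s_1,s_2,s_3\}$ with $m_{s_1s_3} = 2$ and $m_{s_2s_3} = 3$.  The
longest element~$w_0$ has length $N = 6$, $9$, or~$15$.  A \bem{long word} is a
reduced word for~$w_0$.  We use these standard facts: every reduced word
extends on either side to a long word; $(s_1s_3s_2)^{N/3}$ and its reverse are
long words; and any two reduced words for the same element are connected by
braid moves, commutations included.

Fix a vector space $\cV$ of dimension $N-1$ over an ordered field, and nonzero
vectors $g_s(t) \in \cV$ for $s \in \Sigma$ and $t \in \QQ \minus \{0\}$.

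\begin{defn}
A \bem{placement} of a word $(\sigma_1,\ldots,\sigma_p)$ is a choice of nonzero
rational \bem{times} $t_1 < \cdots < t_p$.  We identify it with the list of
vectors $g_{\sigma_i}(t_i)$.  A letter is \bem{early} if its time is negative,
and \bem{late} otherwise.  The \bem{cut} of the placement is the number of
early letters.
\end{defn}

\begin{prop}\label{prop:rigid}
Suppose that the following hold.
\begin{enumerate}
\item[(i)] If one placement of a word with cut~$k$ is linearly independent,
  then so is every placement of that word with cut at most~$k$.
\item[(ii)] Every placement of a long word has a nonzero dependence with
  nonnegative coefficients.
\item[(iii)] Some placement of a long word with cut\/~$0$ is a circuit.
\end{enumerate}
Then every placement of every long word is a circuit.
\end{prop}

The proof follows three lemmas, in which (i)--(iii) are assumed.  By~(i), the
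dependent sublists of a placement are determined by its word~$P$ and its
cut~$k$, so we write $(P,k)$ for any such placement.  Let $E_s$ and $L_s$ be
the spans of the vectors $g_s(t)$ with $t<0$ and $t>0$, respectively.

\begin{lemma}\label{lemma:span}
We have $E_s \subseteq L_s$.  If a placement is a circuit containing an early
(respectively, late) letter~$s$, then its span contains $E_s$
(respectively,~$L_s$).
\end{lemma}
\begin{proof}
By~(i), any $\dim E_s$ of the early vectors $g_s(t)$ form a basis of~$E_s$, and
likewise for~$L_s$.  If an early $g_s(t)$ lay outside~$L_s$, then the word
consisting of $1 + \dim L_s$ copies of~$s$ would be independent with cut~$1$,
and hence with cut~$0$.  This is absurd.  For the second claim, vary the time
of the given letter in a short interval.  The placement remains a circuit, so
all of the resulting vectors lie in the span of the other letters.
\end{proof}

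Say that a letter of a placement \bem{belongs} to a subspace~$\cU$ if it is an
early~$s$ with $E_s \subseteq \cU$, or a late~$s$ with $L_s \subseteq \cU$.
Suppose $P$ is a long word and $(P,k)$ spans~$\cV$.  Then $(P,k)$ has only one
dependence up to scaling.  We call its support \bem{the circuit of $(P,k)$}; it
is positive by~(ii).  By Lemma~\ref{lemma:span}, its span~$\cU$ depends only on
$P$ and~$k$, and the circuit consists of exactly those letters that belong
to~$\cU$.  There are $1 + \dim \cU$ of them.

\begin{lemma}\label{lemma:three}
Given $d+2$ vectors in a space of dimension~$d$, at most two of the sublists of
size $d+1$ are positive circuits.
\end{lemma}
\begin{proof}
If one of them is a circuit, the space of dependences has dimension~$2$.  Three
positive circuits would give three dependences.  Their restrictions to the
three omitted positions form a $3 \times 3$ matrix that is zero on the diagonal
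and positive elsewhere.  Such a matrix has positive determinant.
\end{proof}

\begin{lemma}\label{lemma:braid}
Let $P$ be a long word such that $(P,k)$ spans~$\cV$.
\begin{enumerate}
\item Two consecutive letters of the circuit of $(P,k)$ that are both early or
  both late are never equal.
\item Suppose a braid move on early letters only, or on late letters only,
  turns $P$ into~$P'$, and that $(P',k)$ spans~$\cV$.  Then the circuits of
  $(P,k)$ and $(P',k)$ have the same span.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cU$ be the span of the circuit of $(P,k)$.  Suppose two letters violate
part~1.  Fix the times of the letters before and after the pair, and choose
three times in the intervening gap, on the same side of~$0$ as the pair.  We
can put the pair at any two of these times, and fit in between any letters
of~$P$ that separate it, since those are not in the circuit.  This gives three
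positive circuits among $2 + \dim\cU$ vectors of~$\cU$, contradicting
Lemma~\ref{lemma:three}.

For part~2, we show that at least as many letters belong to~$\cU$ in $(P',k)$
as in $(P,k)$.  The circuit of $(P',k)$ then lies in~$\cU$, and symmetry
finishes the proof.  The count can change only if the two letters $s,s'$ of the
move are adjacent and just one of them, say~$s$, belongs to~$\cU$.  By part~1,
the factor of~$P$ being changed does not contain $ss's$.  So that factor is
$s'ss'$, and the count increases.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Suppose $(P,0)$ is a circuit and $P'$ differs from~$P$ by a braid move.
Deleting the first letter of the changed factor from~$P'$ gives the same word
as deleting the last letter of that factor from~$P$.  So $(P',0)$ spans~$\cV$,
and it is a circuit by Lemma~\ref{lemma:braid}.2.  By~(iii), the proposition
therefore holds for cut~$0$.

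Suppose it fails, and let $k \geq 1$ be the smallest cut for which it does.
For every long word~$P$, deleting the $k$th letter from $(P,k)$ leaves a proper
sublist of the circuit $(P,k-1)$.  Hence $(P,k)$ spans~$\cV$, and its circuit
contains the $k$th letter.  Call $P$ \bem{defective} if this circuit is not all
of~$P$.  For defective~$P$, let $\cU$ be the span of the circuit, and set
\[
  d = \dim \cU, \qquad J = \{s \mid E_s \subseteq \cU\}, \qquad
  J' = \{s \mid L_s \subseteq \cU\}.
\]
Then $1 \leq d \leq N-2$ and $J' \subseteq J$.  Since $(P',k-1)$ is a circuit
for every long word~$P'$,
\begin{equation}\label{eq:count}
  \text{at most $d$ letters of $(P',k-1)$ belong to~$\cU$.}
\end{equation}
Write $P = YZ$, where $Y$ has size~$k$, and let $w$ and~$v$ be the products of
$Y$ and~$Z$.  By Lemma~\ref{lemma:braid}.2, we may replace $Y$ and~$Z$ by any
reduced words for $w$ and~$v$ without changing~$\cU$.

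\smallskip
\emph{Step 1: $J'$ is empty, for every defective~$P$.}
The last letter of~$Y$ lies in~$J$, and by~\eqref{eq:count} it does not lie
in~$J'$.  So all descents of~$w$ lie in $J \minus J'$.  Since $wv = w_0$, every
$s \in J'$ and every $s \notin J$ is a left descent of~$v$.  Every $s \in J'$
is also a right descent of~$v$.  Otherwise $Y$ could be chosen to start with
$w_0sw_0$; deleting that letter and appending~$s$ to~$Z$ would give a long word
violating~\eqref{eq:count}.

Assume $J' \neq \varnothing$.  Write $v = w_{J'}x$ with lengths adding.  A
reduced word for $w_{J'}$ can end in any letter of~$J'$, so
Lemma~\ref{lemma:braid}.1 shows that reduced words for~$x$ have no letters
in~$J'$.  Suppose some letter of~$x$ is adjacent to some $s \in J'$.  By
Lemma~\ref{lemma:root}, the root $w_{J'}x\alpha_s$ then has a positive
coefficient outside~$J'$, although $s$ is a descent of~$v$.  So the letters
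of~$x$ commute with~$J'$.

If $x$ is the identity, then $\Sigma \minus J \subseteq J' \subseteq J$.  This
gives $J = \Sigma$, so all of~$P$ belongs to~$\cU$ and $P$ is not defective.
The only remaining possibility is
\[
  J' = \{a\}, \qquad v = ab, \qquad k = N-2, \qquad
  J \supseteq \{a,s_2\},
\]
where $\{a,b\} = \{s_1,s_3\}$.  If $J = \Sigma$, then $d+1 = N-1$, and any long
word ending in $as_2a$ violates~\eqref{eq:count}.  So $J = \{a,s_2\}$, and $w =
(s_2s_3s_1)^{N/3-1}s_2$.  In type~$A_3$ this makes $d+1 = 4$, and the long word
$as_2abs_2a$ violates~\eqref{eq:count}.  In types $B_3$ and~$H_3$, the element
$w$ has a reduced word beginning with
\[
  s_2s_3s_1s_2s_3s_1s_2 = s_2s_1s_2s_3s_2s_1s_2.
\]
The right side has the factor $s_2bs_2$, contradicting
Lemma~\ref{lemma:braid}.1.

\smallskip
\emph{Step 2: if $d$ is minimal, then $k = d+1 \leq \length(w_J)$.}
From now on, choose the defective word~$P$ with $d$ as small as possible.  Let
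$Y'$ be a reduced word of size~$k$ with at least $d+1$ letters in~$J$, and
extend it to a long word~$P'$.  Any $d+1$ of those letters are dependent in
$(P',k)$, so by minimality of~$d$,
\begin{equation}\label{eq:minimal}
  \text{$Y'$ has exactly $d+1$ letters in~$J$, forming the circuit of
  $(P',k)$.}
\end{equation}
Take $Y = Y_1Y_2$, where $Y_1$ is a $J$-word and $Y_2$ represents the shortest
element of~$\Pi_Jw$.  By Step~1, exactly $d+1$ letters of~$Y$ lie in~$J$.  Let
$R$ be any reduced word for~$w_J$, and let $Y'$ consist of the first $k$
letters of the reduced word~$RY_2$.  It has no more letters outside~$J$ than
$Y$ does, so \eqref{eq:minimal} applies.  In particular the last letter of~$Y'$
lies in~$J$.  If $k > \length(w_J)$, then $Y'$ has a first letter $a \in J$
after~$R$, and choosing $R$ to end in~$a$ contradicts
Lemma~\ref{lemma:braid}.1.  So $k \leq \length(w_J)$.  Thus $Y'$ is a $J$-word,
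and $k = d+1$.

\smallskip
\emph{Step 3: $J = \Sigma$.}
Otherwise choose adjacent letters $a \in J$ and $b \notin J$, and a reduced
$J$-word $T$ of size $d = k-1$ ending in~$a$.  The word $Tba$ is reduced,
because $ba$ has no left descent in~$J$.  Extend it to a long word~$P'$.  The
letters of~$T$, placed early, are independent, so they form a basis of~$\cU$.
If $P'$ were defective, then by Step~1 its circuit would lie in~$Tb$ and
contain~$b$.  This would force $E_b \subseteq \cU$, whereas $b \notin J$.

Hence $(P',k)$ is a circuit, and therefore $(P',k+1)$ spans~$\cV$.  The circuit
of $(P',k+1)$ lies in the dependent subword~$Ta$ and contains its last letter.
So it contains every early~$a$, including the last letter of~$T$.  This
contradicts Lemma~\ref{lemma:braid}.1.

\smallskip
\emph{Step 4: the contradiction.}
Now $J = \Sigma$ and $2 \leq k \leq N-1$.  By~\eqref{eq:minimal}, every reduced
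word of size $k = d+1$, placed early, is a positive circuit in~$\cU$.  Place
the first $k+1$ letters of $(s_1s_3s_2)^{N/3}$ early.  Deleting the first,
second, or last of them leaves a reduced word, since $s_1$ and~$s_3$ commute.
This contradicts Lemma~\ref{lemma:three}.
\end{proof}

\section{Nonpolytopal spheres}\label{sec:non}

\begin{thm}\label{thm:non}
If\/ $\Pi$ has type $A_3$, $B_3$, or~$H_3$, then the sphere
$\Delta((s_1s_2s_3)^p,w_0)$ is not polytopal for any sufficiently large~$p$.
\end{thm}

Assume for the rest of this section that the theorem fails.  By
Lemma~\ref{lemma:gale}, the word $(s_1s_2s_3)^p$ then has a Gale diagram for
every $p \geq N$.  The first step is the usual construction of indiscernibles.

\begin{lemma}\label{lemma:ramsey}
There exist an ordered field~$K$ and vectors $f_s(t) \in K^{N-1}$, for $s \in
\Sigma$ and $t \in \QQ$, with the following properties.
\begin{enumerate}
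\item If $(\sigma_1,\ldots,\sigma_N)$ is a long word and $t_1 < \cdots < t_N$,
  then the vectors $f_{\sigma_i}(t_i)$ form a positive circuit.
\item The sign of any integer polynomial in the coordinates of the vectors at
  times $t_1 < \cdots < t_q$ does not depend on the choice of these times.
\end{enumerate}
\end{lemma}
\begin{proof}
These are first order conditions on an ordered field with a constant for each
coordinate.  By the compactness theorem, it suffices to satisfy any finite set
of them over~$\RR$.  Such a set involves finitely many times and polynomials.
For $1 \leq t \leq p$, let $f_s(t)$ be the vector of the letter~$s$ in the
$t$th factor of a Gale diagram for $(s_1s_2s_3)^p$.  Part~1 holds for these
times.  If $p$ is large, Ramsey's theorem gives a subset of $\{1,\ldots,p\}$ of
any prescribed size on whose increasing tuples each of the given polynomials
has constant sign.
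\end{proof}

We refer to part~2 as \bem{homogeneity}.  It implies that the truth of an
inequality built from the coordinates by field operations, absolute values, and
maxima depends only on the relative order of the times involved.

Fix a long word $P = (\sigma_1,\ldots,\sigma_N)$.  For an increasing list of
times $\tau = (t_1,\ldots,t_N)$, let $\lambda_i(\tau) > 0$ be the absolute
value of the determinant of the vectors $f_{\sigma_h}(t_h)$ with $h \neq i$.
By Cramer's rule,
\begin{equation}\label{eq:dep}
  \sum_{i=1}^N \lambda_i(\tau) f_{\sigma_i}(t_i) = 0.
\end{equation}
Let $I$ be a set of $N+1$ times.  For $1 \leq j \leq N$, let $\tau$ and $\tau'$
be obtained from~$I$ by deleting its $(j+1)$st and its $j$th element,
respectively.  They differ only in their $j$th entries.  Define $X(I)$ to be
the largest of the ratios
\begin{equation}\label{eq:ratio}
  \frac{\lambda_i(\tau)/\lambda_{i'}(\tau)}
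       {\lambda_i(\tau')/\lambda_{i'}(\tau')}
\end{equation}
over all~$j$ and all $i,i' \neq j$.  These ratios are closed under inversion,
so $X(I) \geq 1$.  Set
\[
  \cO = \{x \in K \mid |x| \leq (2X(I))^C \text{ for some integer } C \geq 1
  \text{ and some } I \subset \QQ_{>0}\}.
\]
This is a convex subring of~$K$.  Hence it is a valuation ring, and if $\mm$ is
its maximal ideal, then $\cO/\mm$ is an ordered field.

Let $\Lambda(\tau) \subset K^{N-1}$ be the $\cO$-module spanned by the $N$
summands in~\eqref{eq:dep}.  Any $N-1$ of the summands form a basis for it.
Suppose $\tau$ and~$\tau'$ consist of positive times and differ in one entry.
The ratios~\eqref{eq:ratio} are then units of~$\cO$, so $\Lambda(\tau')$ is a
scalar multiple of $\Lambda(\tau)$.  Any two increasing lists of positive times
are connected by such changes.  Up to scaling, they therefore all give the same
module~$\Lambda$.

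Put $\cV = \Lambda/\mm\Lambda$.  For each $s$ and $t \neq 0$, choose a positive
multiple of $f_s(t)$ that lies in $\Lambda \minus \mm\Lambda$, and let $g_s(t)
\in \cV$ be its image.  A different choice changes $g_s(t)$ by a positive
scalar.

\begin{lemma}\label{lemma:bounded}
The vectors $g_s(t)$ satisfy the hypotheses of Proposition~\ref{prop:rigid}.
Consequently $X(I) \in \cO$ whenever $0 \notin I$.
\end{lemma}
\begin{proof}
For~(ii), take the positive dependence among the chosen multiples of the
vectors~$f_s(t)$, divide by its largest coefficient, and reduce modulo~$\mm$.
For~(iii), note that for positive times the summands in~\eqref{eq:dep} reduce,
after a common scaling, to a basis of~$\cV$ and the negative of its sum.

For~(i), let $y$ be a placement of a word of size $q \leq N-1$, and let $\tau$
consist of positive times.  Write each vector $f_s(t)$ of~$y$ in the basis
given by the first $N-1$ summands in~\eqref{eq:dep}, and divide it by the
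largest absolute value of its coordinates.  Let $\mu(\tau,y)$ be the largest
absolute value of a $q \times q$ minor of the resulting matrix.  For any choice
of~$\tau$, the placement $y$ is independent in~$\cV$ if and only if
$\mu(\tau,y)$ is a unit of~$\cO$.  That is to say,
\[
  \mu(\tau,y)\,(2X(I))^C \geq 1 \quad\text{for some $C$ and some }
  I \subset \QQ_{>0}.
\]
Let $y'$ be a placement of the same word whose cut is at most that of~$y$.
There is an increasing bijection $\varphi$ of~$\QQ$ that carries $y$ to~$y'$
and has $\varphi(0) \geq 0$.  By homogeneity, the displayed inequality passes
from $\tau,y,I$ to $\varphi\tau,y',\varphi I$.  The times in $\varphi\tau$ and
$\varphi I$ are still positive, so (i) follows.

By Proposition~\ref{prop:rigid}, every placement $\tau$ of~$P$ is a circuit
in~$\cV$.  Let $c_i f_{\sigma_i}(t_i)$ be the chosen multiples.  The dependence
among them has coefficients $\lambda_i(\tau)/c_i$.  Its reduction has full
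support, so the ratio of any two coefficients is a unit of~$\cO$.  If $\tau$
and~$\tau'$ differ only in entry~$j$, then they have the same~$c_i$ for all $i
\neq j$.  Hence the ratios~\eqref{eq:ratio} are units.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:non}]
Apply Lemma~\ref{lemma:bounded} to a set~$I$ of negative times.  It gives a
set~$I'$ of positive times and an integer~$C$ with
\begin{equation}\label{eq:compare}
  X(I) \leq (2X(I'))^C.
\end{equation}
By homogeneity, \eqref{eq:compare} holds whenever $I$ lies entirely to the left
of~$I'$.  The reverse of a long word is a long word, so the same argument
applies to the vectors $f_s(-t)$ and the reverse of~$P$.  After enlarging~$C$,
it yields \eqref{eq:compare} whenever $I$ lies entirely to the right of~$I'$.
Any two sets can be compared through a third that lies to the right of both.
Enlarging~$C$ once more, we get \eqref{eq:compare} for all $I$ and~$I'$.

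By homogeneity, one triple $(j,i,i')$ attains the maximum defining $X(I)$ for
every~$I$.  Fix~$I$, and let $t < t'$ be its $j$th and $(j+1)$st elements.
Divide $[t,t']$ into $2C$ intervals.  Replacing $t,t'$ by the endpoints of each
interval in turn gives sets $I_1,\ldots,I_{2C}$.  The ratios~\eqref{eq:ratio}
telescope, so $X(I) = X(I_1) \cdots X(I_{2C})$.  If $X(I')$ is the smallest
factor, then
\[
  X(I')^{2C} \leq X(I) \leq (2X(I'))^C.
\]
Thus $X(I') \leq 2$, and by homogeneity $X \leq 2$ everywhere.  It follows that
$\cO$ consists of the elements bounded by integers, and $\mm$ consists of the
infinitesimals.

Finally, take $\tau = (1,\ldots,N)$, and normalize the coordinates of the
vectors $f_s(t)$ as in the proof of Lemma~\ref{lemma:bounded}.  For $t > N$,
the comparison of a given coordinate with a given rational number does not
depend on~$t$, by homogeneity.  So the coordinates modulo~$\mm$ do not depend
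on~$t$, and for each~$s$ the vectors $g_s(t)$ with $t > N$ are parallel.  But
$P$ has $N > 3$ letters, two of which must be equal.  Its placements at times
greater than~$N$ are therefore not circuits in~$\cV$.  This contradicts
Lemma~\ref{lemma:bounded} and Proposition~\ref{prop:rigid}.
\end{proof}

\section{Polytopal spheres}\label{sec:poly}

\begin{thm}\label{thm:poly}
If no three elements of\/ $\Sigma$ generate a group of type $A_3$, $B_3$,
or~$H_3$, then every word in~$\Sigma$ is polytopal.
\end{thm}

Assume the hypothesis throughout this section.  It says that every connected
triple in the Coxeter graph generates an infinite group.  The descents of an
element generate a finite group, so they never include a connected triple.

Write $U \sim U'$ if two words differ by commutations; this affects neither the
Demazure product nor the complex.  A letter of~$U$ is \bem{final} if
commutations can move it to the end.  Final letters are descents
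of~$\delta(U)$.

For $J \subseteq \Sigma$, factor $x \in \Pi$ as $x^Jx_J$, where $x^J$ is the
shortest element of $x\Pi_J$.  Call $x_J$ the \bem{$J$-tail} of~$x$.  It equals
$w_J$ if all letters of~$J$ are descents of~$x$.  It is unchanged when $x$ is
multiplied on the right by a letter outside~$J$ that commutes with~$J$.

An \bem{inversion} of~$x$ is a positive root~$\beta$ with $x\beta$ negative.
We need the following well-known fact (see \cite{BH}):
\begin{equation}\label{eq:inv}
  (\beta,\beta') > -1 \quad\text{for any two inversions $\beta,\beta'$
  of~$x$.}
\end{equation}
Indeed, otherwise infinitely many roots would be nonnegative combinations of
$\beta$ and~$\beta'$, and all of them would be inversions of~$x$.

The proof of Theorem~\ref{thm:poly} is an induction that shortens the word.
Our first lemma supplies the polytopes, and the next two show that it can
always be applied.  When $Z = tst$, part~2 of the first lemma corresponds to an
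edge subdivision from \cite{Gor}.

\begin{lemma}\label{lemma:expand}
Let $J = \{s,t\}$ with $3 \leq m = m_{st} < \infty$, and let $Z$ be a $J$-word.
\begin{enumerate}
\item Suppose $\delta(U)$ has $J$-tail~$s$ and $\delta(UZ)$ has $J$-tail~$w_J$.
  If\/ $Us$ is polytopal, then so is~$UZ$.
\item Suppose $m = 3$ and $\delta(UZV) = \delta(U\,sts\,V) \neq \delta(UsV)$.
  If\/ $U\,sts\,V$ is polytopal, then so is~$UZV$.
\end{enumerate}
\end{lemma}
\begin{proof}
For part~1, let $x = \delta(U)$ have length~$n$.  Take a Gale diagram for~$Us$
in $\RR^{n-1}$, with vectors $f_i$ on~$U$ and $g$ on the last letter.  Let
$\gamma(j) = (1,j,\ldots,j^{m-2})$.  Any $m$ of these vectors, taken in order
with alternating signs, form a positive circuit in~$\RR^{m-1}$.  Assign
\[
  (f_i,\,\varepsilon\gamma(0)) \text{ to the $i$th letter of~$U$},
  \qquad (g,\,\pm\gamma(j)) \text{ to the $j$th letter of~$Z$},
\]
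where $\varepsilon > 0$ is small and the sign is $+$ for~$s$ and $-$ for~$t$.

A subword representing $\delta(UZ)$ has the form $PY$, with $P \subseteq U$ and
$Y \subseteq Z$, and there are two cases.  In the first, $P$ represents~$xs$
and $Y$ represents~$w_J$.  Then the vectors $f_i$ of~$P$ form a positive
circuit with~$g$, and $Y$ is a positive circuit in the second factor.  So $PY$
is a positive circuit at $\varepsilon = 0$, and hence for small~$\varepsilon$.
In the second case, $P$ represents~$x$, and $Y$ is alternating of size $m-1$
and begins with~$t$.  After rescaling the second factor and the vectors of~$Y$,
the vectors become $(f_i,\gamma(0))$ and $(\varepsilon g,\pm\gamma(j))$.  These
again form a positive circuit at $\varepsilon = 0$, and hence for
small~$\varepsilon$.

For part~2, take a Gale diagram for $U\,sts\,V$, with vectors $g_1,g_2,g_3$ on
the middle three letters.  Keep the vectors on $U$ and~$V$.  Assign to the
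$j$th letter of~$Z$ the vector
\[
  -g_2 + \varepsilon^j g_1 \text{ if it is~$s$}, \qquad
  g_2 + \varepsilon^j g_3 \text{ if it is~$t$}.
\]
A subword representing $\delta(UZV)$ meets~$Z$ in a word~$Y$, which by
hypothesis is one of $t$, $st$, $ts$, $sts$, $tst$.  Its letters in $U$ and~$V$
form a positive circuit with $\{g_2\}$, $\{g_1,g_2\}$, $\{g_2,g_3\}$, or (in
the last two cases) $\{g_1,g_2,g_3\}$, respectively.

As $\varepsilon \to 0$, the vector of any~$t$ tends to~$g_2$.  For consecutive
letters of~$Y$ in positions $i<j$ of~$Z$, the sum of their vectors divided
by~$\varepsilon^i$ tends to~$g_1$ if they read~$st$, and to~$g_3$ if they
read~$ts$.  So the required vectors among $g_1,g_2,g_3$ are limits of
nonnegative combinations of the vectors of~$Y$, and these combinations involve
every letter of~$Y$.  For small~$\varepsilon$, the vectors of the whole subword
therefore span and have a dependence with positive coefficients.
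\end{proof}

In the next two lemmas, $J = \{a,b\}$ with $3 \leq m = m_{ab} < \infty$, and
$\kappa = \kappa_{ab}$.  The $J$-tail of~$x$ \bem{ends in~$ba$} if $a$ is a
descent of~$x$ and $b$ is a descent of~$xa$.

\begin{lemma}\label{lemma:tail}
Let $r \notin J$ be a descent of~$x$.
\begin{enumerate}
\item If the $J$-tail of~$x$ ends in~$ba$ and $r$ is adjacent to~$a$, then
  $m_{ar} = 3$, $m_{br} = 2$, $m \geq 6$, and the $J$-tail equals~$ba$.
\item If the $J$-tail of~$x$ has length at least~$4$, then $r$ commutes
  with~$J$.
\end{enumerate}
\end{lemma}
\begin{proof}
In part~1, the roots $\alpha_r$, $r\alpha_a$, and $a\alpha_b = \alpha_b +
2\kappa\alpha_a$ are inversions of~$x$.  By~\eqref{eq:inv},
\[
  -(\alpha_r,a\alpha_b) = \kappa_{br} + 2\kappa\kappa_{ar} < 1.
\]
Since $\kappa,\kappa_{ar} \geq \frac12$, this forces $m_{br} = 2$, and one of
$m$ and $m_{ar}$ must be~$3$.  If $m = 3$, then $(r\alpha_a,a\alpha_b) =
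\frac12 - 2\kappa_{ar}^2 > -1$.  This gives $m_{ar} \leq 5$, so $\{a,b,r\}$ has
an excluded type.  Hence $m_{ar} = 3$, and $m \geq 6$ by hypothesis.  If the
tail were longer than~$ba$, then $ab\alpha_a$ would be an inversion.  But
$(\alpha_r,ab\alpha_a) = \frac12 - 2\kappa^2 \leq -1$.

For part~2, name the letters so that the tail ends in~$ba$.  By part~1, $r$
commutes with~$a$.  So $r$ is a descent of~$xa$, whose tail ends in~$ab$ and
has length at least~$3$.  By part~1 again, $r$ commutes with~$b$.
\end{proof}

\begin{lemma}\label{lemma:overlap}
Suppose no final letter of\/~$U$ lies in~$J$, and the $J$-tail of $\delta(U)$
ends in~$ba$.  Then $U \sim U_1V$, where the letters of\/~$V$ lie outside~$J$
and commute with~$J$, and $U_1$ ends in a letter $r \notin J$ adjacent to~$a$.
Consequently $m_{ar} = 3$, $m_{br} = 2$, $m \geq 6$, and the $J$-tail of
$\delta(U)$ equals~$ba$.
\end{lemma}
\begin{proof}
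Let $C$ be the set of letters other than~$a$ that commute with~$a$.  Write $U
\sim U_1V$, where $V$ is a $C$-word that is as long as possible.  Set $x =
\delta(U)$, and factor $xa = uv$ with $u = (xa)^C$.  Then $ua$ is the shortest
element of $x\Pi_C$, and this coset contains $\delta(U_1)$.  Since $\Pi_C$
fixes~$\alpha_a$, the letter~$a$ is a descent of both $ua$ and $\delta(U_1)$.
So $U_1$ is nonempty.  Its last letter~$r$ is not in~$C$, by maximality, and it
is not~$a$, because $a$ is not final in~$U$.  Thus $r$ is adjacent to~$a$.

By Lemma~\ref{lemma:root}, a descent outside~$C$ of any element of a coset
of~$\Pi_C$ is also a descent of the shortest element of that coset.  So $r$ is
a descent of~$ua$, and $b$ is a descent of~$u$.

Suppose some letter of~$V$ is adjacent to~$b$.  Every letter of~$V$ occurs
in~$v$, so Lemma~\ref{lemma:root} applies to the inversion $\beta = v\alpha_b$
of~$u$.  It gives a letter $c \in C$ adjacent to~$b$ with
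\[
  (\beta,a\alpha_b) \leq 1 - 2\kappa^2 - 2\kappa_{bc}^2 \leq -1.
\]
The second inequality holds because $\{a,b,c\}$ generates an infinite group.
If $r = b$, then $a\alpha_b$ is an inversion of~$u$,
contradicting~\eqref{eq:inv}.  If $r \neq b$, then Lemma~\ref{lemma:tail}.1 for
$ua$ gives $m_{ar} = 3$ and $m_{br} = 2$.  In that case $a$ and~$b$ are both
descents of~$ur$, so $ra\alpha_b = a\alpha_b + 2\kappa\alpha_r$ is an inversion
of~$u$.  As $(\beta,\alpha_r) \leq 0$, this also contradicts~\eqref{eq:inv}.

Hence $V$ commutes with~$J$.  It follows that $r \neq b$, since $b$ is not
final in~$U$, and that $\delta(U_1)$ has the same $J$-tail as~$x$.  Now apply
Lemma~\ref{lemma:tail}.1 to $\delta(U_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Induct on the size of~$Q$, the empty word being polytopal.  If $Q \sim Q_0s$
and $s$ is not a descent of $\delta(Q_0)$, then $\Delta(Q) = \Delta(Q_0)$.  If
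$Q \sim UssV$, then a Gale diagram for $UsV$ gives one for~$Q$ by repeating a
vector.  Assume that neither of these reductions applies.

Write $Q \sim Q_0F$, where $F$ consists of all the final letters.  These are
distinct commuting descents of $\delta(Q_0)$.  The last letter~$t$ of~$Q_0$ is
not final in~$Q$ and does not occur in~$F$, so it is adjacent to some~$s$
in~$F$.  It commutes with the rest of~$F$, as descents include no connected
triple.  Thus, after commutations, $Q$ ends in~$ts$, and $s$ and~$t$ are
already descents before the last letter is applied.

Set $J = \{s,t\}$ and $m = m_{st} < \infty$.  Write $Q \sim UZ$, where $Z$ is a
$J$-word ending in~$ts$ that is as long as possible.  No final letter of~$U$
lies in~$J$.  If the $J$-tail of $\delta(U)$ has length~$\ell$, then $|Z| \geq
m + 1 - \ell$.

Suppose $\ell \leq 1$.  If $\ell = 0$, move the first letter of~$Z$ into~$U$.
Now the $J$-tail of $\delta(U)$ is a single letter and $|Z| \geq m$, so
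induction and Lemma~\ref{lemma:expand}.1 show that $Q$ is polytopal.

Suppose instead that $\ell \geq 2$.  By Lemma~\ref{lemma:overlap}, we can write
$J = \{a,b\}$ so that the tail is~$ba$, and then $m \geq 6$ and $|Z| \geq 5$.
The lemma also gives a letter~$r$ with $m_{ar} = 3$ and $m_{br} = 2$.  Put $K =
\{a,r\}$ and $G = \{a,b,r\}$, and write
\[
  Q \sim U'YVZ,
\]
where $U \sim U'YV$, the word $Y$ is a $K$-word ending in~$r$, the letters
of~$V$ lie outside~$G$ and commute with~$J$, and $U'$ is as short as possible.
No final letter of~$U'$ lies in~$K$, and no final letter of~$U'$ outside~$G$
commutes with~$G$.

The element $\delta(U'Y)$ has $J$-tail~$ba$ and has descents $a$ and~$r$.  So
$\delta(U'Y) = w\,ara$, where $w$ is shortest in $w\Pi_K$.  Since $b$ is a
descent of~$war$, both $a$ and~$b$ are descents of~$wa$.  Hence the $J$-tail
of~$w$ has length $m-1$ and ends in~$b$.  Lemma~\ref{lemma:overlap} applied
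to~$K$ shows that the $K$-tail of $\delta(U')$ has length at most~$1$, because
$m_{ar} < 6$.  This leaves two cases.

\smallskip
\emph{Case 1: $\delta(U')$ is $w$ or~$wa$.}
The word $U'\,ar\,V\,b$ is shorter than~$Q$, so it is polytopal.  The Demazure
product of $U'\,ar\,V$ has the same $J$-tail as~$war$, namely~$b$.  By
Lemma~\ref{lemma:expand}.1, the word
\[
  U'\,ar\,V\,aZ \sim U'\,ara\,VZ
\]
is polytopal.  Its Demazure product is~$\delta(Q)$.  The letter~$r$ does not
occur in~$VZ$, and $wa$ and $w\,ara$ lie in different cosets of $\Pi_{\Sigma
\minus r}$, so $\delta(U'aVZ) \neq \delta(Q)$.  By Lemma~\ref{lemma:expand}.2,
$Q$ is polytopal.

\smallskip
\emph{Case 2: $\delta(U') = wr$.}
Let $y$ be $w$ or~$wb$.  Its $J$-tail has length at least~$4$, so $yr > y$ by
Lemma~\ref{lemma:tail}.2.  We claim that every descent $c \notin G$ of~$yr$
commutes with~$G$.  Indeed, $c$ and~$r$ are both descents of~$yr$, so $c$ is a
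descent of~$y$, and it commutes with~$J$ by Lemma~\ref{lemma:tail}.2.  If $c$
were adjacent to~$r$, then $r$ would be a descent of~$yc$.  But $yc$ has the
same $J$-tail as~$y$, so the same lemma forbids this.

By the claim and the minimality of~$U'$, we have $U' = U_2b$.  Here
$\delta(U_2)$ is $wr$ or~$wbr$.  The last letter of~$U_2$ lies in~$G$ for the
same reasons.  It is not~$b$, since $Q$ has no repeated letter $bb$.  It is
not~$r$, since $r$ is not final in~$U'$.  So it is~$a$.  As $a$ is not a
descent of~$wr$, we conclude that
\[
  \delta(U_2) = wbr = w'\,rar
\]
with $w'$ shortest in $w'\Pi_K$.  Write $U_2 \sim U''Y'$, where $Y'$ is a
$K$-word that is as long as possible.  By Lemma~\ref{lemma:overlap}, the
element $\delta(U'')$ is $w'$, $w'r$, or~$w'a$.

We next exclude~$w'a$.  The element $w'r = wba$ has descent~$r$, and its
$J$-tail has length $m-3$ and ends in~$b$.  So $w'rb$ has descent~$r$, and its
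$J$-tail has length $m-4$ and ends in~$ba$.  Lemma~\ref{lemma:tail}.1 forces $m
= 6$.  Moreover $b$ is a descent of~$w'$.  Also $a$ is a descent of~$w'b$,
because $a$ and~$r$ are both descents of $w'br$.  So the $J$-tail of~$w'a$ has
length at least~$3$ and ends in~$ba$.

The letter~$b$ is not a descent of~$w'a$.  If it were, then
\[
  a\alpha_b = \alpha_b + \sqrt3\,\alpha_a \quad\text{and}\quad
  rba\alpha_b = 2\alpha_b + \sqrt3\,\alpha_a + \sqrt3\,\alpha_r
\]
would be inversions of~$w'$ with inner product~$-1$.  If $\delta(U'')$
were~$w'a$, then neither $a$ nor~$b$ would be final in~$U''$, and the length of
the tail would contradict Lemma~\ref{lemma:overlap}.

Thus $\delta(U'')$ is $w'$ or~$w'r$, and so $\delta(U''\,rab) = w$.  Consider
the word
\[
  Q^+ = U''\,rar\,b\,YVZ \sim (U''\,rab)(rY)\,VZ,
\]
which has $\delta(Q^+) = \delta(Q)$.  The word $U''\,rab\,ar\,V\,b$ is shorter
than~$Q$, so it is polytopal.  The argument of Case~1, with $U''\,rab$ and $rY$
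in place of $U'$ and~$Y$, now shows that $Q^+$ is polytopal.

By Lemma~\ref{lemma:expand}.2, we may replace $rar$ by~$Y'$ and so finish the
proof, provided that $\delta(U''\,rb\,YVZ) \neq \delta(Q)$.  To check this,
note that $\delta(U''\,rb) = w'r$.  So $\delta(U''\,rb\,Y)$ has length at most
$\length(w') + 3 = \length(w)$, and
\[
  \length\delta(U''\,rb\,YZ) \leq \length(w) + m < \length(w) + m + 1
  = \length\delta(U'YZ).
\]
These two distinct Demazure products lie in the same coset of~$\Pi_G$, hence in
different cosets of $\Pi_{\Sigma \minus G}$.  They therefore remain distinct
when $V$ is appended.  Since $VZ \sim ZV$, this is what we needed.
\end{proof}

\section{Multi-associahedra}\label{sec:multi}

Let $\Pi$ be finite, let $c$ be a word using each simple reflection once, and
let $w_0(c)$ be the lexicographically first subword of $ccc\cdots$
representing~$w_0$.  The \bem{multi-cluster complex} of \cite{CLS} is the
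sphere $\Delta(c^kw_0(c),w_0)$.

\begin{thm}\label{thm:multi}
There is an integer $k_0$, independent of\/~$\Pi$, such that for $k \geq k_0$
the multi-cluster complex is polytopal if and only if every irreducible
component of\/~$\Pi$ has rank at most~$2$.
\end{thm}
\begin{proof}
One direction is Theorem~\ref{thm:poly}; it is also in \cite{CLS}.  For the
other, choose $p$ large enough for all three types in Theorem~\ref{thm:non},
and set $k_0 = 3p$.  A component of rank at least~$3$ contains a triple $J =
\{s_1,s_2,s_3\}$ of one of these types.  The word $c^k$ contains $Q_0 =
(s_1s_2s_3)^p$, and $w_0(c)$ contains a reduced word $R$ for $w_Jw_0$.  A
subword of~$Q_0R$ representing~$w_0$ must use all of~$R$, since it has at most
$\length(w_J)$ letters in~$Q_0$.  So $\delta(Q_0R) = w_0$, and $\Delta(Q_0R) =
\Delta(Q_0)$ is not polytopal.  By Lemma~\ref{lemma:gale}, no word containing
$Q_0R$ is polytopal.
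\end{proof}

\begin{remark}
The last sentence of the proof shows that nonpolytopality is the typical
behavior.  In a finite Coxeter group with a component of rank at least~$3$, the
proportion of words of size~$M$ that are polytopal tends to~$0$ exponentially
as $M \to \infty$.
\end{remark}

For $n \geq 2k+1$, the vertices of $\Delta_{n,k}$ are the diagonals of a convex
$n$-gon with at least $k$ vertices on each side.  Its faces are the sets
containing no $k+1$ pairwise crossing diagonals.  This is the multi-cluster
complex of type $A_{n-2k-1}$ \cite{PP,Stu}.  Its centrally symmetric analogue
for the $2n$-gon, studied by Soll and Welker \cite{SW}, is the multi-cluster
complex of type $B_{n-k}$ \cite[Section~2]{CLS}.  Theorem~\ref{thm:multi}
therefore has the following consequence.

\begin{cor}\label{cor:multi}
Let $k \geq k_0$.  The complex $\Delta_{n,k}$ is polytopal if and only if $n
\leq 2k+3$.  The complex of centrally symmetric $k$-triangulations of the
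$2n$-gon is polytopal if and only if $n \leq k+2$.\hfill$\square$
\end{cor}

\section{Open problems}\label{sec:open}

The proof of Theorem~\ref{thm:non} gives no value for~$k_0$.  The realization
of $\Delta_{10,3}$ in \cite{CS} shows that $k_0 \geq 4$.

\begin{problem}
Find the smallest~$k$ for which $\Delta_{2k+4,k}$ is not polytopal.
\end{problem}

Our obstruction needs long words in a fixed rank, so it says nothing about the
opposite regime.

\begin{question}
Is $\Delta_{n,2}$ polytopal for every~$n$?
\end{question}

Two weaker forms of realizability also survive.  The first holds in type~$A_3$
by \cite{BCL}.  The second is untouched because Section~\ref{sec:non} uses the
multiplication in the coordinate field, and not only the signs of determinants.

\begin{question}
Is every spherical subword complex the complex of cones of a complete
simplicial fan?  Is every one the boundary of an oriented matroid polytope?
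\end{question}

\end{document}
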